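\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{newdef}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Absence of flat bands for the Lam\'e and Stokes operators\\ on periodic planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

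\begin{document}
\maketitle

\begin{abstract}
The spectrum of a periodic elliptic boundary value problem is a union of bands. A band which collapses to a point is an eigenvalue of infinite multiplicity and corresponds to trapped waves. We consider the Lam\'e system of isotropic elasticity and the Stokes system on a smooth connected planar domain, periodic in one or in two directions, with a compact period cell.
\begin{enumerate}
\item We construct a sequence of real Floquet multipliers such that, at any fixed frequency, only finitely many of them admit a Bloch solution.
\item The Lam\'e operator has purely absolutely continuous spectrum. Each boundary component may be clamped or traction free. The shear modulus is constant; the density and the bulk modulus are arbitrary smooth positive periodic functions.
\item The Stokes operator with the no-slip condition has purely absolutely continuous spectrum.
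\end{enumerate}
No symmetry, smallness or genericity is assumed, and the cell may contain any finite number of holes. The results cover perforated elastic planes, corrugated elastic strips, periodic channels and periodic porous media. The proof reduces the Bloch problem to a boundary equation in which the large parameter multiplies a smoothing Hankel operator.
\end{abstract}

\section{Introduction}

A basic question about a periodic medium is whether it can trap a wave, that is, whether the governing operator has an eigenvalue. Thomas \cite{Th} excluded this for periodic Schr\"odinger operators by moving the quasi-momentum far into the complex domain. His method has been extended to many operators on the whole space, among them the isotropic Maxwell operator \cite{Mo}; see the surveys \cite{Su,Ku}.

Less is known when the periodicity lies in the shape of the boundary. For scalar operators in simply connected planar waveguides, absolute continuity was proved by Sobolev and Walthoe \cite{SW} and by Shargorodsky and Sobolev \cite{SS}, who straighten the domain by a conformal or quasi-conformal map. Friedlander \cite{Fr} treated scalar waveguides with a mirror symmetry. The preprint \cite{KT} concerns perforated structures, and its absolute continuity statement is for the scalar Schr\"odinger operator with Dirichlet conditions. Recently Fu and Huang \cite{FH} excluded flat bands for generic scalar operators in divergence form on the whole space.

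In this article we consider the two classical systems of continuum mechanics. The bands and gaps of periodic elastic waveguides, and of elliptic systems in perforated planes, have been studied extensively; see, for example, \cite{NRT,CNT,BT}. To our knowledge, flat bands had not been excluded for the Lam\'e or the Stokes system on periodic domains of general shape, even for a homogeneous strip with curved walls. We exclude them on all smooth periodic planar domains with a compact cell.

\subsection{Floquet--Bloch theory in brief}\label{s:FB}

Let $\Lambda\subset\R^2$ be a lattice of rank $d\in\{1,2\}$ with basis $\ell_1,\dots,\ell_d$, and let $\Omega$ be a $\Lambda$-invariant domain. A \emph{Bloch solution} with quasi-momentum $k\in\C^d$ is a solution of the eigenvalue equation and the boundary conditions, smooth up to the boundary, such that
\begin{equation}\label{bloch}
{\bf u}(x+\ell_j)=e^{ik_j}{\bf u}(x),\qquad j=1,\dots,d .
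\end{equation}
For the Stokes system the pressure is part of the solution and must also satisfy \eqref{bloch}. The numbers $e^{ik_j}$ are the \emph{multipliers}.

The operator on $\Omega$ is the direct integral, over $k\in[-\pi,\pi]^d$, of the operators defined by the same quadratic form on fields satisfying \eqref{bloch}. These have discrete spectra $E_1(k)\le E_2(k)\le\cdots$. A \emph{flat band} is a number which belongs to these spectra for a set of $k$ of positive measure. The flat bands are exactly the eigenvalues of the operator on $\Omega$; see \cite{Ku}.

\subsection{Summary of results}

The domains and operators are defined in Section \ref{s:setting}.
\begin{enumerate}
\item \emph{Theorem \ref{t:bloch}}: There is a sequence of quasi-momenta $k^{(n)}\in\C^d$ with real multipliers such that, for each $E\in\R$ and all large $n$, the only Bloch solution with data $(k^{(n)},E)$ is zero.
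\item \emph{Theorem \ref{t:ac}(a)}: For each $E\in\R$, the quasi-momenta of nonzero Bloch solutions form a proper analytic subset of $\C^d$. In a waveguide they form a discrete set.
\item \emph{Theorem \ref{t:ac}(b)}: The Lam\'e and Stokes operators have purely absolutely continuous spectrum. In particular they have no flat bands and no trapped modes.
\end{enumerate}

\subsection{Scalar equations versus elasticity}

A conformal map changes the Laplacian only by a scalar factor. The shape of a simply connected waveguide therefore becomes a term of order zero, which is negligible at large complex $k$. The Lam\'e and Stokes systems have no such invariance.

\begin{question}
Can the shape of the boundary alone produce a flat band in a homogeneous isotropic elastic body, or in a viscous fluid, in the plane?
\end{question}

We show that it cannot, although the shape now enters the \emph{leading} term. By the Kolosov--Muskhelishvili formula \cite{Mu}, a static displacement satisfies $\bar u=\mathrm{const}\cdot\bar f-\bar zf'-g$ with $f,g$ holomorphic. If $f$ grows at exponential rate $n$, then $\bar zf'$ is $n$ times larger than $f$. Elimination of $g$ from the boundary condition gives an equation $(nA+B)\chi=0$, where $A$ is a Hankel operator related to the form studied by Friedrichs \cite{Fri}. Since $A$ is compact, neither term dominates.

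We use two facts instead. First, $A$ is symmetric and smoothing, so it has only $O(n^\eps)$ eigenvalues of modulus at least $1/n$. Second, a suitable choice of the multipliers makes $B$ accretive. Together these give $\|(nA+B)^{-1}\|=O(n^\eps)$ along a sequence. The frequency-dependent terms can be absorbed into the unknown, up to errors $O(n^{-\delta})$.

Holomorphic phases with nondegenerate critical points come from Bukhgeim's work on inverse problems \cite{Bu}; phases which are real on part of the boundary appear in \cite{IUY,GT}. Our estimate for $nA+B$ uses perturbation determinants in the manner of the theory of Keldysh pencils \cite{GK}.

\subsection{Outline of the paper}

Section \ref{s:setting} puts both systems in a common complex form. Section \ref{s:cauchy} collects facts on Cauchy integrals. In Section \ref{s:weights} we construct the weights which determine the multipliers, and in Section \ref{s:model} we estimate the model operator $nA+B$. Theorem \ref{t:bloch} is proved in Section \ref{s:main} and Theorem \ref{t:ac} in Section \ref{s:ac}. Appendix \ref{s:app} contains a lemma on meromorphic functions.

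\subsection{Notation}
\begin{enumerate}
\item $z=x_1+ix_2$, $\partial=\partial_z$ and $\db=\partial_{\bar z}$. We put $X=\overline\Omega/\Lambda$ and $\Gamma=\partial X$. Periodic functions are regarded as functions on $X$.
\item $\tau$ is the unit tangent of $\Gamma$, with $X$ on its left, and $\partial_\tau$ is the arclength derivative. We put $D=\bar\tau\partial_\tau$, so that $Df=\partial f+\bar\tau^2\db f$ on $\Gamma$.
\item $\|\cdot\|_s$ is the norm of $H^s(\Gamma)$, and $\langle f,g\rangle=\oint_\Gamma fg\,dz$.
\item $f_n=O_s(\alpha_n)$ means $\|f_n\|_s\le C\alpha_n$, and $O_\infty$ means $O_s$ for every $s$. We write $f_n\approx g_n$ if $f_n-g_n=O_{-s}(n^{-\delta})$ for some $s,\delta>0$.
\item Constants never depend on $n$. Estimates containing $\eps$ hold for every $\eps>0$, with constants depending on $\eps$. The exponent $\delta>0$ may decrease from line to line.
\end{enumerate}

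\section{Admissible Domains and the Two Operators}\label{s:setting}

\subsection{Admissible domains}

\begin{newdef}
A connected open set $\Omega\subsetneq\R^2$ is \emph{admissible} if it is $\Lambda$-invariant, has $C^\infty$ boundary, and $X=\overline\Omega/\Lambda$ is compact.
\end{newdef}

If $d=2$, then $X$ is a torus with $h\ge1$ discs removed. If $d=1$, then $X$ is an annulus with $h\ge0$ discs removed. We call the boundaries $\Gamma_1,\dots,\Gamma_h$ of the discs \emph{holes}, and the two boundary circles of the annulus \emph{walls}. In both cases $X$ has Euler characteristic $-h$, and the first homology of $\Omega$ is generated by loops around the lifted holes.

\subsection{The Lam\'e and Stokes operators}

Let $\mu>0$ be constant. Let $\lambda,\rho\in C^\infty(X)$ be real, with $\lambda+\mu>0$ and $\rho>0$. Each component of $\Gamma$ is declared to be \emph{clamped} or \emph{free}.

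The \emph{Lam\'e operator} is the self-adjoint operator in $L^2(\Omega,\rho\,dx;\C^2)$ associated with the form
\[
\int_\Omega\lambda|\dv{\bf u}|^2+\tfrac\mu2|\nabla{\bf u}+\nabla{\bf u}^T|^2
\]
on the $H^1$ fields which vanish on the clamped components. Its eigenvalue equation is
\begin{equation}\label{lame}
-\mu\Delta{\bf u}-\nabla\big((\lambda+\mu)\dv{\bf u}\big)=E\rho{\bf u},
\end{equation}
with ${\bf u}=0$ on the clamped components and zero traction on the free ones.

The \emph{Stokes operator} is associated with the form $\mu\int_\Omega|\nabla{\bf u}|^2$ on $\{{\bf u}\in H^1_0:\dv{\bf u}=0\}$. It acts in the closure of this space in $L^2(\Omega,\rho\,dx;\C^2)$. Here all components are clamped, and the equation is
\begin{equation}\label{stokes}
-\mu\Delta{\bf u}+\nabla q=E\rho{\bf u},\qquad\dv{\bf u}=0 .
\end{equation}
After dividing by $\mu$ we may take $\mu=1$.

\subsection{A common complex form}

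Put $m=1/(\lambda+2)\in(0,1)$ for \eqref{lame} and $m=0$ for \eqref{stokes}. Define
\[
a=\frac{m+1}4>0,\qquad b=\frac{m-1}4<0,\qquad c=\frac{E\rho}2,\qquad
\beta=\begin{cases}a&\text{on clamped components},\\ b&\text{on free components}.\end{cases}
\]

\begin{lemma}\label{l:complex}
Let $E\in\R$, and consider a real solution of either boundary value problem. Put $u=u_1+iu_2$ and $v=\bar u$. Put $p=(\lambda+2)\dv{\bf u}+i\curl{\bf u}$ for \eqref{lame}, and $p=-q+i\curl{\bf u}$ for \eqref{stokes}. Then
\begin{equation}\label{system}
\db p=-c\bar v,\qquad\db v=bp+a\bar p\qquad\text{in }\Omega .
\end{equation}
On free components $2\partial_\tau u=p\tau$. On all components
\begin{equation}\label{bc}
\partial v=-\bar\tau^2(bp+\beta\bar p).
\end{equation}
\end{lemma}

\begin{proof}
In complex notation, the left side of \eqref{lame}, or of the first equation in \eqref{stokes}, is $-2\db p$. Also $2\partial u=\dv{\bf u}+i\curl{\bf u}=m\re p+i\im p$, so $\partial u=ap+b\bar p$. This gives \eqref{system}.

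The traction for the outer normal $\nu=-i\tau$ is
\[
(\lambda+1)(\dv{\bf u})\,\nu+2\bar\nu\,\db u=-i(p\tau-2\partial_\tau u).
\]
Thus $Dv=\frac12\bar\tau^2\bar p$ on free components, while $Dv=0$ on clamped ones. Since $Dv=\partial v+\bar\tau^2\db v$ and $a-\frac12=b$, we obtain \eqref{bc}.
\end{proof}

\section{Cauchy Integrals on the Period Cell}\label{s:cauchy}

\subsection{The projections $\cC$ and $\cN$}

If $d=1$, let $K(z',z)=\frac\pi{\ell_1}\cot\frac{\pi(z'-z)}{\ell_1}$. If $d=2$, place the origin outside $\overline\Omega$ and let
\[
K(z',z)=\zeta_\Lambda(z'-z)-\zeta_\Lambda(z')+\zeta_\Lambda(z),
\]
where $\zeta_\Lambda$ is the Weierstrass zeta function. In both cases $K$ is antisymmetric and periodic in each variable. Near $X\times X$ it is holomorphic apart from the pole $1/(z'-z)$. The Cauchy--Pompeiu formula on $X$ reads
\begin{equation}\label{CP}
f={\sf C}f+T\db f,\qquad{\sf C}f(z)=\frac1{2\pi i}\oint_\Gamma K(z',z)f(z')\,dz',\qquad Tg(z)=-\frac1\pi\int_XK(z',z)g(z')\,dA(z').
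\end{equation}
These operators have the classical mapping properties of their planar versions (see, for example, \cite{Ve}):
\begin{itemize}
\item ${\sf C}$ maps $H^s(\Gamma)$ to $H^{s+1/2}(X)$ for $s\ge0$.
\item $T$ maps $L^r(X)$ to $W^{1,r}(X)$ for $1<r<\infty$, preserves $C^\infty(X)$, and $\db T=1$.
\item The trace $\cC f=({\sf C}f)|_\Gamma$ differs by a smoothing operator from the projection onto the nonnegative Fourier modes on each component of $\Gamma$.
\end{itemize}

By \eqref{CP}, $\cC$ is a projection. Put $\cN=1-\cC$. Then
\begin{equation}\label{Nf}
\cN(f|_\Gamma)=(T\db f)|_\Gamma\qquad\text{for }f\in C^\infty(X).
\end{equation}
Let $\cO$ be the space of distributions on $\Gamma$ with $\cN f=0$, and let $\cO^s=\cO\cap H^s(\Gamma)$. Thus $\cO^\infty$ consists of the traces of holomorphic functions in $C^\infty(X)$, and we identify these functions with their traces.

The antisymmetry of $K$ and the Plemelj formula give $\langle\cC f,g\rangle=\langle f,\cN g\rangle$. Hence $\cO$ is the annihilator of $\cO^\infty$. It is preserved by $D$ and by multiplication by elements of $\cO^\infty$. For $g\in\cO^\infty$ and $\psi\in C^\infty(\Gamma)$,
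\begin{equation}\label{rules}
\cN(gf)=\cN(g\,\cN f),\qquad\text{and}\qquad\cN\psi-\psi\cN\ \text{ is smoothing}.
\end{equation}
In particular $f\mapsto\cN(\psi f)$ is smoothing on $\cO$.

Conjugation reverses Fourier modes, so $\cN\bar f=\overline{\cC f}$ up to a smoothing operator. Therefore, if $\psi$ has no zeros,
\begin{equation}\label{elliptic}
f=\cN f+\overline{\psi^{-1}\cN(\psi\bar f)}+\mathcal S_\psi f,
\end{equation}
where $\mathcal S_\psi$ is real-linear and smoothing. The bounds in \eqref{rules} and \eqref{elliptic} are uniform when $\psi$ is multiplied by locally constant functions of modulus one.

We also use the Weierstrass theorem: on an open Riemann surface every divisor is principal \cite[\S26]{Fo}. Applied to a neighborhood of $X$, it provides elements of $\cO^\infty$ with any prescribed finite set of zeros in $X$.

\subsection{Two lemmas}

\begin{lemma}\label{l:split}
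Let $s>0$. If $f_n=O_0(\alpha_n)$ and $f_n=O_s(\alpha_n)+O_\infty(n\alpha_n)$, then $f_n=O_s(n^\eps\alpha_n)$.
\end{lemma}

\begin{proof}
The Fourier modes of order at most $n^{\eps/s}$ contribute at most $Cn^\eps\alpha_n$ to $\|f_n\|_s$. For any $r>s$, the other modes contribute at most $C\alpha_n+C_rn^{1-(r-s)\eps/s}\alpha_n$. Take $r$ large.
\end{proof}

Suppose that $g\in\cO^\infty$ vanishes in $X$ only at finitely many points $t_j\in\Gamma$, and that these zeros are simple. Fix $g_j\in\cO^\infty$ with $g_j(t_i)=\delta_{ij}$, and define
\[
Z_gf=g^{-1}\Big(f-\sum_jf(t_j)g_j\Big),\qquad f\in C^\infty(\Gamma).
\]

\begin{lemma}[Division]\label{l:div}
\leavevmode
\begin{enumerate}
\item[(a)] $Z_g$ preserves $\cO^\infty$. Its transpose $Z_g^t$ preserves $\cO$, is inverse there to multiplication by $g$, and preserves the relation $\approx$.
\item[(b)] For $Y\in C^\infty(\Gamma)$ we have $\|\cN Y\|_{-1}\le C\|\cN(gY)\|_{3/5}$.
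\end{enumerate}
\end{lemma}

\begin{proof}
By Taylor's formula, $Z_g$ maps $H^{s+2}$ to $H^s$ for integers $s\ge0$. Hence $Z_g^t$ preserves $\approx$. If $f\in\cO^\infty$, then $Z_gf$ is continuous on $X$, holomorphic inside and smooth on $\Gamma$, so it lies in $\cO^\infty$. It follows that $Z_g^t$ preserves $\cO$. Finally, $Z_g(gf)=f$ and $gZ_gf-f\in\cO^\infty$. Transposing these two relations completes (a).

For (b), put $f=\cN(gY)$. Then $Y-Z_gf=Z_g\cC(gY)\in\cO^\infty$, so $\cN Y=\cN Z_gf$. Moreover
\[
\|Z_gf\|_{-1}\le C\|Z_gf\|_{L^1(\Gamma)}\le C\|f\|_{C^{1/10}(\Gamma)}\le C\|f\|_{3/5}.\qedhere
\]
\end{proof}

\section{Holomorphic Weights with Real Multipliers}\label{s:weights}

\subsection{The phase}

\begin{prop}\label{p:phase}
There is a holomorphic function $w=\varphi+iy$, smooth on $\overline\Omega$, with the following properties.
\begin{enumerate}
\item[(a)] $y$ is locally constant on $\partial\Omega$. For $\ell\in\Lambda$, the difference $w(z+\ell)-w(z)$ is a constant in $\R+2\pi i\Z$.
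\item[(b)] $w'$ has exactly $2h$ zeros in $X$, all simple. They are the minimum point $z_j^-$ and the maximum point $z_j^+$ of $\varphi$ on each hole $\Gamma_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Minimize $\int_X|\nabla y|^2$ among real functions which are constant on each lifted hole, subject to the following condition. If $d=1$, then $y$ is periodic and equals $0$ and $1$ on the two walls. If $d=2$, then $y(z+\ell_1)=y(z)+2\pi$ and $y(z+\ell_2)=y(z)$. A minimizer is nonconstant, harmonic and smooth up to the boundary, and it has zero flux through each hole. It is therefore the imaginary part of a single-valued holomorphic function $w$ on $\Omega$. This proves (a).

The differential $dw$ is real along $\Gamma$, so it extends by reflection to the Schottky double of $X$. The double has Euler characteristic $-2h$, so $dw$ has $2h$ zeros there, counted with multiplicity. The extrema of $\varphi$ on the holes account for all of them.
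\end{proof}

On each hole we distinguish one of the two critical points:
\begin{equation}\label{zj}
z_j=z_j^-\ \text{ if $\Gamma_j$ is clamped},\qquad z_j=z_j^+\ \text{ if $\Gamma_j$ is free}.
\end{equation}
Fix $\sigma\in\cO^\infty$ with simple zeros at $z_1,\dots,z_h$ and no other zeros in $X$. The quotient $\sigma/\bar\sigma$ is smooth on $\Gamma$.

\subsection{The amplitude}

The next proposition is what allows an arbitrary number of holes.

\begin{prop}\label{p:amp}
There is a holomorphic function $W_0$, smooth and without zeros on $\overline\Omega$, such that $W_0(z+\ell)/W_0(z)$ is a real constant for each $\ell\in\Lambda$, and
\begin{equation}\label{kappa}
\kappa:=\beta\bar\tau^2\,\frac{\overline{W_0}}{W_0}=\gamma\,\bar\tau\,\frac\sigma{\bar\sigma}\quad\text{on }\Gamma,\qquad\gamma=|\beta|e^{-i\vartheta}.
\end{equation}
Here $\vartheta\in C^\infty(\Gamma)$ is real and $|\vartheta|<\pi/2$.
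\end{prop}

\begin{proof}
Put $\eta=\sgn(\beta\,\partial_\tau\varphi)$ on $\Gamma$. By \eqref{zj}, $\eta$ jumps from $-1$ to $1$ at $z_j$, and from $1$ to $-1$ at the other critical point on $\Gamma_j$. It is constant on each wall.

\emph{Choice of $\vartheta$.} Let $\mathcal M$ be the finite-dimensional space of normal derivatives $\partial_\nu U$, where $U$ is real and harmonic on $X$, constant on each hole, and zero on the walls if $d=1$. We claim that there is a smooth $\vartheta$ with $|\vartheta|<\pi/2$ and
\begin{equation}\label{moments}
\oint_\Gamma\vartheta g\,|dz|=\frac\pi2\oint_\Gamma\eta g\,|dz|\qquad\text{for all }g\in\mathcal M .
\end{equation}
The functionals on the left form an open convex subset of $\mathcal M^*$. If the claim fails, separation gives a nonzero $g=\partial_\nu U\in\mathcal M$ with $\oint\eta g\,|dz|\ge\oint|g|\,|dz|$. Thus $\eta g\ge0$, and $g$ vanishes at every $z_j^\pm$.

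It follows that $\partial U/w'$ is holomorphic and continuous on $X$. It is purely imaginary on $\Gamma$, because $\tau\,\partial U$ is imaginary and $\tau w'$ is real there. Hence it is constant, and $U=C_1y+C_2$. If $d=2$, then $C_1=0$ because $y$ is not periodic. If $d=1$, then $C_1=0$ because $y$ takes different values on the two walls. So $g=0$, a contradiction.

\emph{Construction of $W_0$.} Let $\Theta$ be the bounded harmonic function on $X$ with boundary values $\vartheta+\frac\pi2(1-\eta)$. Elements of $\mathcal M$ have integral zero. By \eqref{moments} and Green's formula, $\Theta$ therefore has zero flux around each hole. Hence $\Theta=\arg f$ for a zero-free holomorphic function $f$ on $\Omega$ with positive multipliers.

At $z_j$ the boundary values of $\Theta$ jump by $-\pi$, and so do those of $\arg(z-z_j)$. The difference has smooth boundary values. Thus $f/(z-z_j)$ is smooth and nonzero near $z_j$. In the same way $f$ has a simple pole at the other critical point on $\Gamma_j$. Consequently $G=w'f/\sigma^2$ is smooth and has no zeros on $\overline\Omega$. Since $\tau w'=\partial_\tau\varphi$ and $f/|f|=\eta e^{i\vartheta}$ on $\Gamma$,
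\begin{equation}\label{argG}
G/|G|=(\sgn\beta)\,e^{i\vartheta}\,\bar\tau\,\bar\sigma/\sigma\qquad\text{on }\Gamma .
\end{equation}

On a hole, $\bar\tau$ has winding number $1$. The winding number of $\bar\sigma/\sigma$ is odd, because $\sigma/|\sigma|$ is continuous except for one change of sign. So $G$ has even winding number around each hole, and it has a holomorphic square root $W_0$ on $\Omega$. The multipliers of $W_0$ are real. Finally $\overline{W_0}/W_0=\bar G/|G|$, so \eqref{argG} gives \eqref{kappa}.
\end{proof}

\subsection{The weights and their oscillation}

For $n\in\mathbb N$ put
\[
W_n=W_0e^{nw},\qquad e_n=\overline{W_n}/W_n=e_0\,e^{-2iny}.
\]
The multipliers of $W_n$ are real, so $e_n$ is periodic. We denote by $k^{(n)}\in\C^d$ a quasi-momentum of $W_n$.

\begin{lemma}\label{l:osc}
For $f\in H^{1/2}(X)$,
\begin{align*}
\|T(e_nf)\|_{L^2(X)}+\|T(e_nf)\|_0&\le Cn^{-1/12}\|f\|_{H^{1/2}(X)},\\
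\|T(e_nf)\|_{C^{1/2}(X)}+\|T(e_nf)\|_{2/3}+\|Tf\|_{2/3}&\le C\|f\|_{H^{1/2}(X)}.
\end{align*}
\end{lemma}

\begin{proof}
The second line follows from $H^{1/2}(X)\subset L^4(X)$. Indeed, functions in $W^{1,4}(X)$ lie in $C^{1/2}(X)$ and have traces in $H^{2/3}(\Gamma)$.

For the first line, let $\psi\in C^1(X)$ and cut out smoothly the discs of radius $r$ about the points $z_j^\pm$. Elsewhere $|\nabla y|\ge r/C$, so one integration by parts gives
\[
\Big|\int_Xe_n\psi\Big|\le C(r^2+n^{-1}r^{-2})\|\psi\|_{C^1}.
\]
Take $r=n^{-1/4}$. The form $\int_Xe_nfg$ then has norm $O(n^{-1/2})$ on $H^3\times H^3$ and $O(1)$ on $L^2\times L^2$. By interpolation it has norm $O(n^{-1/12})$ on $H^{1/2}\times H^{1/2}$. Now use duality and the identities
\[
\int_XT(e_nf)\,g=-\int_Xe_nf\,Tg,\qquad\langle T(e_nf),g\rangle=2i\int_Xe_nf\,{\sf C}g.\qedhere
\]
\end{proof}

\section{The Model Operator is Invertible Along a Sequence}\label{s:model}

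Fix $S\in C^\infty(X)$ with $\db S=b$. It is a periodic substitute for the function $\bar z$ in the Kolosov--Muskhelishvili formula. Define the real-linear \emph{model operator}
\[
M_n\chi=\cN\big(nSw'\chi+\gamma\bar\tau\bar\chi\big),\qquad\chi\in\cO .
\]
It does not depend on $E$.

\begin{prop}\label{p:model}
There are $\delta>0$ and an infinite set $\mathbb I\subset\mathbb N$ such that, for $n\in\mathbb I$,
\begin{enumerate}
\item[(a)] $|e^{2iny}-1|\le Cn^{-\delta}$ on $\Gamma$;
\item[(b)] $\|\chi\|_{-s}\le C_{s,\eps}\,n^\eps\|M_n\chi\|_{-s}$ for all $s>0$ and $\chi\in\cO^{-s}$.
\end{enumerate}
\end{prop}

The proof is given in Section \ref{s:pfmodel}. We begin with an $L^2$ estimate.

\subsection{A linear pencil}

Regard $\cO^0$ as a real Hilbert space with inner product $(\chi,g)=\re\oint\bar\chi g\,|dz|$. Define bounded operators $A,B$ on it by
\[
(A\chi,g)=\re\oint_\Gamma Sw'\chi g\,dz,\qquad(B\chi,g)=\re\oint_\Gamma\gamma\bar\chi g\,|dz| .
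\]
Then $A$ is symmetric. Since $\re\gamma>0$, we have $(B\chi,\chi)\ge\|\chi\|_0^2/C$.

\begin{lemma}\label{l:pencil}
For each $L\ge1$ there is $t\in[L,2L]$ such that $tA+B$ is invertible and $\|(tA+B)^{-1}\|\le C_\eps L^\eps$ for every $\eps>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a self-adjoint pencil of finite codimension.} By Lemma \ref{l:arg} there are $g_1,g_2\in\cO^\infty$, without zeros on $\Gamma$, such that $\gamma g_1\bar g_2>0$ on $\Gamma$. Let $G_j$ denote multiplication by $g_j$ on $\cO^0$. Its range is closed and has finite codimension. Let $r$ be the real codimension of the range of $G_2$.

Put $A_1=G_1^*AG_2$ and $B_1=G_1^*BG_2$, so that
\[
(A_1\chi,g)=\re\big\langle\cN(Sw'g_1g_2\chi),g\big\rangle,\qquad(B_1\chi,g)=\re\oint_\Gamma\gamma g_1\bar g_2\,\bar\chi g\,|dz| .
\]
Both operators are symmetric, and $B_1$ is positive definite. Since $A_1$ factors through a smoothing operator, the eigenvalues of $A_2=B_1^{-1/2}A_1B_1^{-1/2}$ decay faster than any power of their index. Let $\Sigma_L\subset\R$ be the spectrum of $-LA_2$. The number $N_L$ of its points of modulus at least $1/4$ satisfies
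\begin{equation}\label{NL}
N_L\le C_\eps L^\eps .
\end{equation}

\emph{Step 2: a perturbation determinant.} Pass to the complexification of the real Hilbert space. Let $\mathcal T$ be the triangle with vertices $\frac12$, $1$ and $-\frac34+2i$; it contains $i$ in its interior. For $\zeta\notin\Sigma_L$ put
\[
\mathcal R(\zeta)=G_2(LA_1+\zeta B_1)^{-1}G_1^*,\qquad\varrho(\zeta)=1+\dist(\zeta,\Sigma_L)^{-1}.
\]
Then $\|\mathcal R(\zeta)\|\le C\varrho(\zeta)$. All constants in this proof are independent of $L$.

Since $A$ is self-adjoint and $B$ is strictly accretive, $\|(LA+iB)^{-1}\|\le C$. The operators $(LA+iB)^{-1}$ and $\mathcal R(i)$ agree on the range of $(LA+iB)G_2$. Hence
\[
K_0=(LA+iB)^{-1}B\qquad\text{and}\qquad K_1=\mathcal R(i)B
\]
are uniformly bounded and differ by an operator of rank at most $r$.

The resolvent identity $\mathcal R(i)-\mathcal R(\zeta)=(\zeta-i)\mathcal R(i)B\mathcal R(\zeta)$ holds with the factors in either order. It gives
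\[
\big(1+(\zeta-i)K_1\big)^{-1}=1-(\zeta-i)\mathcal R(\zeta)B .
\]
Therefore
\begin{equation}\label{factor}
LA+\zeta B=(LA+iB)\big(1+\mathcal F(\zeta)\big)\big(1+(\zeta-i)K_1\big),
\end{equation}
where $\mathcal F(\zeta)=(\zeta-i)(K_0-K_1)(1+(\zeta-i)K_1)^{-1}$. This operator has rank at most $r$, and norm at most $C\varrho(\zeta)$ near $\overline{\mathcal T}$.

The function $\mathcal D(\zeta)=\det(1+\mathcal F(\zeta))$ is meromorphic near $\overline{\mathcal T}$, with only real poles. It satisfies $\mathcal D(i)=1$ and $|\mathcal D|\le C\varrho^r$. We also have the standard bound $|\mathcal D|\,\|(1+\mathcal F)^{-1}\|\le(1+\|\mathcal F\|)^r$. Thus, for a large constant $C_0$, \eqref{factor} yields
\begin{equation}\label{majorant}
\|(LA+\zeta B)^{-1}\|\le\mathcal H(\zeta):=C_0\,\frac{\varrho(\zeta)^{r+1}}{|\mathcal D(\zeta)|},\qquad\mathcal H\ge1,
\end{equation}
at all points of $\overline{\mathcal T}\setminus\Sigma_L$ where $\mathcal D\ne0$.

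\emph{Step 3: averaging.} Let $\omega$ be the harmonic measure of $\mathcal T$ at $i$. It has bounded density, because $\mathcal T$ is convex. Jensen's inequality gives
\[
\int\log\varrho\,d\omega\le2\log\int\varrho^{1/2}\,d\omega\le C+2\log(1+N_L).
\]
After multiplying $\mathcal D$ by a real-rooted polynomial to remove its poles, subharmonicity gives
\[
\int\log|\mathcal D|\,d\omega\ge\log|\mathcal D(i)|=0 .
\]
So $\int\log\mathcal H\,d\omega\le C+C\log(1+N_L)$. The integrand is nonnegative, and the side $[\frac12,1]$ has positive harmonic measure. Hence $\mathcal H(\zeta)\le C(1+N_L)^C$ for some $\zeta\in[\frac12,1]\setminus\Sigma_L$. Take $t=L/\zeta$ and use \eqref{NL} and \eqref{majorant}.
\end{proof}

\subsection{Proof of Proposition \ref{p:model}}\label{s:pfmodel}

Let $r_0$ be the number of components of $\Gamma$, and let $J$ be a large integer. By Dirichlet's approximation theorem there is an integer $1\le n_0\le J^{2r_0}$ with $\dist(n_0y/\pi,\Z)\le J^{-2}$ on $\Gamma$. Put $L=n_0J$, so that $L\ge J\ge L^{1/(2r_0+1)}$.

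Take $t$ from Lemma \ref{l:pencil}, and let $n\in[L,2L]$ be a multiple of $n_0$ with $|n-t|\le n_0$. Then $|e^{2iny}-1|\le4\pi/J$ on $\Gamma$, which is (a). Moreover
\[
nA+B=\frac nt(tA+B)+\Big(1-\frac nt\Big)B,\qquad\Big|1-\frac nt\Big|\le\frac1J .
\]
For large $J$, a Neumann series gives $\|(nA+B)^{-1}\|\le C_\eps n^\eps$. Let $\mathbb I$ be the set of integers $n$ obtained in this way.

To prove (b), let $f\in C^\infty(\Gamma)$. Inverting the adjoint of $nA+B$, we find $g\in\cO^0$ with $\|g\|_0\le Cn^\eps\|f\|_0$ and
\[
((nA+B)\xi,g)=\re\langle\xi,f\rangle\qquad\text{for all }\xi\in\cO^0 .
\]
Since $\cO^0$ is invariant under multiplication by $i$, this says that
\begin{equation}\label{dual}
nSw'g+\bar\gamma\bar\tau\bar g-f\in\cO .
\end{equation}
By \eqref{elliptic}, $g=O_s(\|f\|_s)+O_\infty(n\|g\|_0)$. So $g$ is smooth, and Lemma \ref{l:split} gives $\|g\|_s\le Cn^{2\eps}\|f\|_s$. Pairing \eqref{dual} with $\chi\in\cO^{-s}$ gives
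\[
\re\langle\chi,f\rangle=\re\langle nSw'\chi+\gamma\bar\tau\bar\chi,\,g\rangle=\re\langle M_n\chi,g\rangle .
\]
Since $f$ is arbitrary, (b) follows.\qed

\section{Large Real Multipliers Admit No Bloch Solutions}\label{s:main}

\begin{thm}\label{t:bloch}
Let $\Omega$ be admissible, and consider the Lam\'e problem \eqref{lame} or the Stokes problem \eqref{stokes}. For each $E\in\R$, there are only finitely many $n\in\mathbb I$ for which a nonzero Bloch solution with quasi-momentum $k^{(n)}$ exists.
\end{thm}

The proof occupies this section. Fix $E$, and suppose that nonzero solutions exist for infinitely many $n\in\mathbb I$. From now on $n$ runs through these values.

\subsection{Reduction to an identity on the boundary}

The equations and the multipliers are real, so the space of Bloch solutions is invariant under complex conjugation. We may therefore take a real solution and apply Lemma \ref{l:complex}. Write
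\[
p=W_nP,\qquad v=W_nV .
\]
Then $P,V\in C^\infty(X)$ are not both zero, and
\begin{equation}\label{PV}
\db P=-ce_n\bar V,\qquad\db V=bP+ae_n\bar P .
\end{equation}

Fix $R\in C^\infty(X)$ with $\db R=ac$. Define two further periodic functions by
\[
F=W_n^{-1}(\partial p+Rp),\qquad Q=W_n^{-1}\big(\partial v-(\partial S)p+Rv\big)-SF .
\]
They are chosen so that their $\db$-derivatives contain only oscillating terms. Indeed, \eqref{system} and its complex conjugate give
\begin{equation}\label{FQ}
\begin{split}
\db F&=-e_n\big(bc\,\bar P+(\partial c+cR)\bar V\big),\\
\db Q&=e_n\big((\partial a+aR)\bar P+c(\partial S)\bar V\big)-S\,\db F .
\end{split}
\end{equation}

On $\Gamma$ we have $DS=\partial S+b\bar\tau^2$. Hence \eqref{bc} and \eqref{kappa} give
\begin{equation}\label{bdry}
Q+SF+(DS)P+\kappa_n\bar P=RV\quad\text{on }\Gamma,\qquad\kappa_n=\kappa\,e^{-2iny}.
\end{equation}
From $\partial p=Dp-\bar\tau^2\db p$ we also obtain
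\begin{equation}\label{Fbdry}
F=nw'P+DP+(W_0'/W_0+R)P+c\bar\tau^2e_n\bar V\quad\text{on }\Gamma .
\end{equation}

\subsection{The solution is controlled by the trace of $P$}

Put $N=\|P\|_0+\|V\|_0$. By \eqref{CP}, \eqref{PV} and Lemma \ref{l:osc},
\begin{gather*}
\|P\|_{L^2(X)}\le CN+Cn^{-1/12}\|V\|_{H^{1/2}(X)},\\
\|V\|_{H^{1/2}(X)}\le CN+C\|P\|_{L^2(X)},\qquad\|P\|_{H^{1/2}(X)}\le CN+C\|V\|_{L^2(X)} .
\end{gather*}
For large $n$, both $H^{1/2}(X)$ norms are therefore at most $CN$. In particular $N>0$, and we normalize $N=1$. Thus
\begin{equation}\label{interior}
\|P\|_{H^{1/2}(X)}+\|V\|_{H^{1/2}(X)}\le C .
\end{equation}
By \eqref{Nf}, \eqref{PV}, \eqref{FQ} and Lemma \ref{l:osc},
\begin{equation}\label{almost}
\cN P,\ \cN F,\ \cN Q=O_0(n^{-1/12}),\qquad\cN P,\ \cN F,\ \cN Q,\ \cN V=O_{2/3}(1).
\end{equation}

\begin{lemma}\label{l:V}
We have $\|V\|_0\le Cn^{-1/4}$. Consequently $\|P\|_0\to1$.
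\end{lemma}

\begin{proof}
On clamped components $V=0$. On free components $|\partial_\tau v|=|p|/2$, and we integrate $\partial_\tau v$ in the direction of increasing $\varphi$.

On a free wall, $|\partial_\tau\varphi|\ge1/C$, and for large $n$ we have $v\to0$ as $\varphi\to-\infty$. So $|V|$ is bounded by the convolution of $|P|$ with $Ce^{-n|s|/C}$, where $s$ is arclength. Its $L^2$ norm is $O(n^{-1})$.

On a free hole $\Gamma_j$ we integrate from $z_j^-$ along the two arcs leading to $z_j^+$. On each arc $|\varphi(s)-\varphi(s')|\ge|s-s'|^2/C$, because the critical points are nondegenerate. Young's inequality now gives $V=f+O_0(n^{-1/2})$, where
\[
f=v(z_j^-)/W_n\ \text{ on each free hole }\Gamma_j,\qquad f=0\ \text{ on the rest of }\Gamma .
\]

Since $y$ is locally constant on $\Gamma$, we have $\bar f=\psi_nf$, where $\psi_n$ is $W_0/\overline{W_0}$ times a locally constant function of modulus one. Apply \eqref{elliptic} with $\psi=\psi_n^{-1}$. Together with \eqref{almost}, this gives $f=O_{2/3}(1)+O_0(n^{-1/2})$.

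As $H^{2/3}\subset L^\infty$, the $L^2$ norm of $f$ on the arc of length $n^{-1/2}$ centered at $z_j^-$ is $O(n^{-1/4})$. On $\Gamma_j$, the function $|f|$ is comparable to $|f(z_j^-)|e^{-n(\varphi-\varphi(z_j^-))}$. This arc therefore carries a fixed fraction of its $L^2(\Gamma_j)$ norm.
\end{proof}

\subsection{The trace of $P$ is concentrated at low frequencies}

Put $P_+=\cC P$ and $F_+=\cC F$. Introduce the smoothing Hankel operator
\[
Hf=\cN(Sf),\qquad f\in\cO .
\]
Apply $\cN$ to \eqref{bdry}, and use \eqref{rules}, \eqref{almost} and Lemma \ref{l:V}. We obtain
\begin{equation}\label{projected}
HF_++\cN\big((DS)P_+\big)+\cN(\kappa_n\bar P)=r_n,\qquad\|r_n\|_0\le Cn^{-1/12},\quad\|r_n\|_{2/3}\le C .
\end{equation}
The second term is $O_\infty(1)$. By \eqref{Fbdry}, $F_+=O_{-1}(n)$, so the first term is $O_\infty(n)$. Now \eqref{elliptic} with $\psi=\kappa_n$ shows that $P=O_{2/3}(1)+O_\infty(n)$. Lemma \ref{l:split} gives the first of the bounds
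\begin{equation}\label{regular}
\|P\|_{2/3}\le Cn^\eps,\qquad\|P\|_{C^{1/6}(X)}\le Cn^\eps .
\end{equation}
The second follows from the first by \eqref{CP}, Lemma \ref{l:osc} and the embedding $H^{7/6}(X)\subset C^{1/6}(X)$.

\subsection{$P$ almost vanishes at one point of each hole}

Identity \eqref{bdry} involves only the tangential derivative of the displacement. Each hole imposes one more condition, which explains the choice \eqref{zj}.

\begin{lemma}\label{l:tip}
We have $|P(z_j)|\le Cn^{\eps-1/12}$ for $j=1,\dots,h$.
\end{lemma}

\begin{proof}
\emph{Free holes.} Since $u$ is single-valued, $\oint_{\Gamma_j}p\,dz=2\oint_{\Gamma_j}du=0$. That is,
\[
\oint_{\Gamma_j}e^{n(\varphi-\varphi(z_j))}\,W_0P\tau\,|dz|=0 .
\]
The positive weight is concentrated at distance $O(n^{-1/2})$ from the nondegenerate maximum $z_j=z_j^+$. The H\"older bound in \eqref{regular} gives the assertion.

\emph{Clamped holes.} Here $z_j=z_j^-$. Let $r$ denote the distance to $z_j$, and put $\tau_j=\tau(z_j)$. Subtract from $S$ a quadratic polynomial in $\sigma$, so as to obtain $S_j$ with
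\[
\db S_j=b,\qquad|S_j|\le Cr^3\ \text{ on }\Gamma,\qquad|S_j|\le Cr\ \text{ on }X .
\]
By \eqref{PV}, $\db(V-S_jP)=e_n(a\bar P+cS_j\bar V)$.

The point $z_*=z_j-i\tau_jn^{-1/2}$ lies outside $X$. Hence the function
\[
g_n(z)=\tfrac12n^{-3/2}\,\partial_{z'}^2K(z_*,z)
\]
belongs to $\cO^\infty$. It satisfies $|g_n|\le C(1+\sqrt n\,r)^{-3}$ on $X$. By Stokes' theorem,
\begin{equation}\label{tiptest}
\oint_\Gamma(V-S_jP)g_n\,dz=2i\int_Xe_n(a\bar P+cS_j\bar V)g_n .
\end{equation}

The left side is $O(n^{-3/2})$, because $V=0$ on $\Gamma_j$. On the right, \eqref{interior} bounds the term containing $\bar V$ by
\[
C\|V\|_{L^4(X)}\|rg_n\|_{L^{4/3}(X)}\le Cn^{-5/4}.
\]
By \eqref{regular}, replacing $a\bar P$ by its value at $z_j$ changes the remaining term by $O(n^{\eps-13/12})$. Since $a\ge1/4$, we conclude that
\[
|P(z_j)|\cdot\Big|n\int_Xe_ng_n\Big|\le Cn^{\eps-1/12}.
\]

It remains to bound the second factor from below. Put $z=z_j+\tau_jn^{-1/2}\xi$ with $\xi=\xi_1+i\xi_2$. The rescaled domain tends to the half-plane $\xi_2>0$, and $g_n\to-\tau_j^{-3}(\xi+i)^{-3}$. Also $n(w(z)-w(z_j))\to\alpha\xi^2$, where $\alpha>0$ because $z_j$ is the minimum point of $\varphi$ on $\Gamma_j$. By dominated convergence, the second factor tends to the modulus of
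\[
\int_0^\infty\!\!\int_\R\frac{e^{-4i\alpha\xi_1\xi_2}}{(\xi_1+i\xi_2+i)^3}\,d\xi_1\,d\xi_2
=\pi i\int_0^\infty(4\alpha\xi_2)^2e^{-4\alpha\xi_2(\xi_2+1)}\,d\xi_2 .
\]
The inner integral was computed by closing the contour in the lower half-plane. The result is not zero.
\end{proof}

By \eqref{almost} and interpolation, $\cN P=O_{3/5}(n^{-\delta})$. Thus Lemma \ref{l:tip} implies $|P_+(z_j)|\le Cn^{-\delta}$. Put $\chi_0=Z_\sigma P_+\in\cO^\infty$. Then
\begin{equation}\label{chi0}
\sigma\chi_0=P+O_0(n^{-\delta}),\qquad\sigma\chi_0=O_{2/3}(n^\eps).
\end{equation}

\subsection{Reduction to the model operator; proof of Theorem \ref{t:bloch}}

By \eqref{Fbdry} and \eqref{almost},
\begin{equation}\label{Fn}
n^{-1}F_+\approx w'P_+ .
\end{equation}

\emph{Step 1: removal of the term containing $DS$.} By \eqref{projected}, $HF_+=O_0(1)$. Since $H$ is smoothing, \eqref{rules} and \eqref{Fn} give
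\[
\cN(w'HP_+)=H(w'P_+)=O_0(n^{-\delta}).
\]
This function is also $O_\infty(1)$, so it is $O_{3/5}(n^{-\delta})$ by interpolation. Lemma \ref{l:div}(b), with $g=w'$, yields $HP_+\approx0$. Since $D$ preserves $\cO$,
\[
\cN\big((DS)P_+\big)=\cN D(HP_+)-H(DP_+)\approx-H(DP_+).
\]

Put $\Psi=F_+-DP_+\in\cO^\infty$ and
\[
f_n=H\Psi+\cN(\kappa\,\overline{\sigma\chi_0}).
\]
By \eqref{projected}, \eqref{chi0} and Proposition \ref{p:model}(a), we have $f_n\approx0$. By \eqref{projected}, \eqref{regular} and \eqref{chi0}, we also have $f_n=O_{2/3}(n^\eps)$. As $\eps$ is arbitrary, interpolation gives
\begin{equation}\label{fn}
f_n=O_{3/5}(n^{-\delta}).
\end{equation}

\emph{Step 2: change of unknown.} Define the distribution
\[
\chi=n^{-1}Z_\sigma^tZ_{w'}^t\Psi\in\cO .
\]
By Lemma \ref{l:div}(a), the identity $nw'\sigma\chi=\Psi$ holds exactly. This absorbs the lower order terms of \eqref{Fbdry}, including those which depend on $E$. By \eqref{chi0} and \eqref{Fn}, $n^{-1}\Psi\approx w'\sigma\chi_0$. Lemma \ref{l:div}(a) therefore also gives
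\begin{equation}\label{chi}
\chi\approx\chi_0 .
\end{equation}

\emph{Step 3: division by $\sigma$.} The function $Y=nH(w'\chi)+\gamma\bar\tau\bar\chi_0$ is smooth on $\Gamma$. By \eqref{rules} and \eqref{kappa},
\[
\cN(\sigma Y)=H\Psi+\cN(\kappa\,\overline{\sigma\chi_0})=f_n .
\]
Lemma \ref{l:div}(b) and \eqref{fn} give $\cN Y\approx0$. In view of \eqref{chi}, this means that $M_n\chi\approx0$.

Proposition \ref{p:model}(b) now shows that $\chi\approx0$. By \eqref{chi0} and \eqref{chi}, $P\approx0$; that is, $\|P\|_{-s}\le Cn^{-\delta}$ for some $s,\delta>0$. Interpolating with $\|P\|_{2/3}\le Cn^\eps$, for $\eps$ small enough, we find that $\|P\|_0\to0$. This contradicts Lemma \ref{l:V} and proves Theorem \ref{t:bloch}.\qed

\section{Absolute Continuity of the Spectrum}\label{s:ac}

\begin{thm}\label{t:ac}
Let $\Omega$ be admissible, and let $\mathcal A$ be the Lam\'e operator or the Stokes operator of Section \ref{s:setting}.
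\begin{enumerate}
\item[(a)] For each $E\in\R$, the set $\mathcal Z_E$ of $k\in\C^d$ which admit a nonzero Bloch solution is a proper analytic subset of $\C^d$.
\item[(b)] The spectrum of $\mathcal A$ is purely absolutely continuous.
\end{enumerate}
\end{thm}

\begin{proof}
(a) The boundary value problems \eqref{lame} and \eqref{stokes} are elliptic in the sense of Agmon, Douglis and Nirenberg \cite{ADN}. After conjugation by the exponential with quasi-momentum $k$, they define Fredholm operators between fixed Sobolev spaces on $X$ and $\Gamma$. These operators depend polynomially on $(k,E)$, and their kernels consist of smooth functions.

Near any point, a Lyapunov--Schmidt reduction identifies the kernel with that of a finite matrix depending analytically on $(k,E)$. The set $\mathcal Z$ on which the kernel is nontrivial is therefore locally the common zero set of finitely many analytic functions. By Theorem \ref{t:bloch}, $\mathcal Z_E\ne\C^d$. In particular $\mathcal Z_E$ has empty interior.

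(b) We first check that $(k,E_j(k))\in\mathcal Z$ for real $k\notin2\pi\Z^d$. For the Lam\'e operator this is elliptic regularity. For the Stokes operator, de Rham's theorem and elliptic regularity provide a smooth pressure $q$ on $\overline\Omega$. The differences $c_j=q(\cdot+\ell_j)-e^{ik_j}q$ are constants, and
\[
(e^{ik_l}-1)c_j=(e^{ik_j}-1)c_l .
\]
Some multiplier differs from $1$. So we can add a constant to $q$ which makes all the $c_j$ vanish.

Next, cover the real points of $\mathcal Z$ by countably many neighborhoods as in (a). Let $(k,E)\in\mathcal Z$ be a real point. By (a), one of the local defining functions has a nonzero Taylor series in $k$ at this point. Hence some $k$-derivative $f$ (possibly of order zero) of its real or imaginary part satisfies $f(k,E)=0$ and $\nabla_kf(k,E)\ne0$. Only countably many functions $f$ occur. By the implicit function theorem, the real part of $\mathcal Z$ is contained in countably many smooth graphs
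\[
k_l=\psi(k',E),
\]
where $k'$ denotes the other components of $k$.

Let $\mathcal E\subset\R$ be a Borel null set. The smooth map $(k',E)\mapsto(k',\psi(k',E))$ takes the part of its domain where $E\in\mathcal E$ to a null set. So for almost every $k$, no eigenvalue $E_j(k)$ lies in $\mathcal E$. By the direct integral decomposition, the spectral projection of $\mathcal A$ on $\mathcal E$ is zero.
\end{proof}

\begin{remark}
The constancy of $\mu$ is used in Lemma \ref{l:complex}. The smoothness of the boundary is what makes the Hankel operators smoothing. We make no claim for a variable shear modulus, for boundaries with corners, or in three dimensions.
\end{remark}

\appendix
\section{Meromorphic functions with prescribed boundary argument}\label{s:app}

\begin{lemma}\label{l:arg}
For every real $\vartheta\in C^\infty(\Gamma)$ there are $g_1,g_2\in\cO^\infty$, without zeros on $\Gamma$, such that $e^{-i\vartheta}g_1\bar g_2>0$ on $\Gamma$.
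\end{lemma}

\begin{proof}
The functions $\vartheta$ with this property form an additive group $\mathcal G$. Taking $g_1=e^g$ and $g_2=1$, we see that $\mathcal G$ contains the subspace $\mathcal I=\{\im g:g\in\cO^\infty\}$. This subspace is closed and has finite codimension in $C^\infty(\Gamma;\R)$. Indeed, it is defined by the vanishing of the finitely many periods of the conjugate differential of the harmonic extension.

Let $\mathcal V$ be the vector space of quotients $g_1/g_2$, where $g_1,g_2\in\cO^\infty$ and $g_2$ has no zeros on $\Gamma$. By the Weierstrass theorem, $\mathcal V$ contains $K(\cdot,z)$ for all $z\notin\Gamma$ close to $\Gamma$, on either side. A distribution annihilating these functions has a Cauchy integral which vanishes on both sides of $\Gamma$. It is then zero by the jump relation. Thus $\mathcal V$ is dense in $C^\infty(\Gamma)$.

Choose $f_1,\dots,f_N\in\mathcal V$ whose imaginary parts span $C^\infty(\Gamma;\R)/\mathcal I$. For small $t\in\R^N$, the function $\im\log(1+\sum t_jf_j)$ belongs to $\mathcal G$. Its class modulo $\mathcal I$ is a smooth function of $t$ with surjective differential at $t=0$. So $\mathcal G/\mathcal I$ is a subgroup of a finite-dimensional vector space and contains a neighborhood of zero. It is therefore the whole space.
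\end{proof}

\end{document}
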